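\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}

\title{Phase transitions for diffusively coupled expanding maps and related cellular automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that expanding maps with symmetric, diffusive nearest neighbor coupling can have a phase transition. For every coupling strength in $(0,1/2)$, we construct a local map for which the system on $\Z^d$ has several invariant measures of bounded variation, although on every finite torus it has only one absolutely continuous invariant measure. The local map can be a continuous piecewise linear interval map if $d\geq2$, and a real analytic circle map for every $d\geq1$. Earlier examples used a directed or a discontinuous coupling. In the proof we give labels to intervals of values, so that the system mimics an arbitrary cellular automaton with a small error rate.
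\end{abstract}

\maketitle

\section{Introduction}

Put a number from $[0,1]$ on every site of $\Z^d$, and repeat two operations. First, apply the same expanding map $f$ to each number. Next, let each site keep a fraction $1-\epsilon$ of its number, and share the rest equally among its $2d$ neighbors. This is the diffusively coupled map lattice \cite{kaneko}, a basic model of chaos in space and time. The only randomness is in the initial condition, which we draw from a smooth distribution.

Does the system forget which distribution we started from? Or can the coupling create long-range order, so that the infinite system remembers something that every finite system forgets? Can this happen in dimension one? Can it happen if all the maps involved are analytic?

These questions go back to Bunimovich and Sinai \cite{BS}, who studied a weakly coupled chain by methods from statistical mechanics, and conjectured that stronger coupling leads to phase transitions. Weak coupling is now well understood. Bricmont and Kupiainen \cite{BK} treated analytic circle maps. Keller and Liverani \cite{KL} proved, for mixing piecewise expanding interval maps in every dimension, that there is exactly one invariant measure of bounded variation.

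Less is known about stronger coupling. Miller and Huse \cite{MH} observed an Ising-like transition in simulations of a diffusively coupled lattice on $\Z^2$. The first rigorous examples are due to Gielis and MacKay \cite{GM}; see also \cite{mackay,demaere}. They reproduce a probabilistic cellular automaton, by letting the map at a site depend discontinuously on the neighbors. The closest work to ours is by Bardet and Keller \cite{bardet}. They obtained a phase transition on $\Z^2$ with a linear coupling, for a continuous piecewise linear map and also for an analytic circle map. Their coupling is directed: as in the automaton of Toom \cite{toom}, a site is influenced only by its northern and eastern neighbors. To our knowledge, no phase transition has been proved for the diffusive coupling itself, in any dimension.

In this paper we prove that such transitions exist. We do so for interval maps when $d\geq2$, and for analytic circle maps, with an analytic version of the coupling, when $d\geq1$. As in the earlier rigorous examples, the map $f$ is constructed for the purpose. We prove nothing about the particular map of \cite{MH}.

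Our method comes from the work of Fey and Liu \cite{FL} on a sandpile growth model, in which real masses are also shared equally among neighbors. They cover the possible masses by finitely many labeled intervals, and check that the new label of a site is determined by its old label and the unordered list of its neighbors' labels. Thus a finite state cellular automaton mimics their model. We use this idea in the opposite direction: we begin with the automaton, then choose the intervals, and choose $f$ last.

The main obstacle is symmetry. In Toom's automaton, a site adopts the majority among itself and its northern and eastern neighbors. A site in state 0 must therefore become 1 if its northern and eastern neighbors are 1 and the other two are 0, and must stay 0 if it is the other way round. A diffusive coupling produces the same sum in both cases. We get around this by letting the sites take random names, and carry out the computation for every possible ordering of their neighbors. A second obstacle is that the names have to be produced by the deterministic map $f$, so that they are not independent. We need estimates for them that are uniform in space and time.

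Section \ref{definitionssection} contains the definitions. In Section \ref{resultssection} we state the results, and derive the phase transition from a general theorem on mimicking. The labels and their transition rule are the subject of Section \ref{automatonsection}. We construct the interval map in Section \ref{intervalsection} and the circle map in Section \ref{circlesection}, and treat finite tori in Section \ref{torisection}. Section \ref{openproblems} lists what remains open.

\section{Definitions}
\label{definitionssection}

Let $\D_r=\{v\in\Z^d:\sum_i|v_i|\leq r\}$. We fix an enumeration $u_0,u_1,\ldots,u_{2d}$ of $\D_1$, with $u_0=0$ and $u_i=e_i$ for $1\leq i\leq d$. For a function $x$ of the sites, we write
$$
x[v]=\big(x(v+u_0),x(v+u_1),\ldots,x(v+u_{2d})\big).
$$

We consider two models. In the {\em interval lattice}, the local state space is $X=[0,1]$, and the coupling is
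$$
\Phi(y)(v)=y(v)+\frac{\epsilon}{2d}\sum_{w\sim v}\big(y(w)-y(v)\big).
$$
In the {\em circle lattice}, $X=\R/\Z$ and
$$
\Phi(y)(v)=y(v)+\frac{\epsilon}{2d}\sum_{w\sim v}\frac{\sin 2\pi\big(y(w)-y(v)\big)}{2\pi}.
$$
A {\em local map} for the interval lattice is a continuous map $f:X\to X$ with finitely many linear pieces and $|f'|>2$. A local map for the circle lattice is a real analytic map $f:X\to X$ with $f'>2$. We apply $f$ to a configuration coordinatewise. The evolution is
$$
x_{t+1}=F(x_t),\qquad F=\Phi\circ f.
$$
The map $F$ is continuous on the compact space $X^{\Z^d}$. The same formulas define the system on a {\em finite torus} $\Lambda=(\Z/\ell\Z)^d$, with $\ell\geq3$.

\begin{definition}
A probability measure $\mu$ on configurations is {\em regular}, with constant $C$, if
$$
\Big|\int\partial_v\varphi\,d\mu\Big|\leq C\sup|\varphi|
$$
for every site $v$ and every $C^1$ function $\varphi$ of finitely many coordinates. A {\em phase} is a regular $F$-invariant probability measure on $X^{\Z^d}$.
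\end{definition}

The regular measures are the measures of bounded variation of \cite{KK,KL}. Their finite-dimensional marginals have densities of bounded variation. Regularity with a given constant is preserved by mixtures, translations and weak limits.

\medskip

{\bf Remark }
It would be too weak to ask only for absolutely continuous marginals, since then uniqueness can fail even for weak coupling \cite{JJ}.

\medskip

A {\em cellular automaton} is given by a finite set $A$ of symbols and a rule $H:A^{2d+1}\to A$. Let $\eta_t(v)$, for $t\geq0$ and $v\in\Z^d$, be random symbols, with $\eta_0$ deterministic. For $t\geq1$, there is an {\em error} at $(v,t)$ if $\eta_t(v)\neq H(\eta_{t-1}[v])$.

\begin{definition}
We call $\eta$ a {\em $\delta$-perturbation} of $H$ if for every finite set $S$ of space-time points,
$$
\PP(\mbox{error at every point of }S)\leq\delta^{|S|}.
$$
We call it a {\em strong $\delta$-perturbation} if for every $t\geq1$ and every finite $S\subset\Z^d$,
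$$
\PP(\mbox{error at every point of }S\times\{t\}\mid\eta_0,\ldots,\eta_{t-1})\leq\delta^{|S|}.
$$
\end{definition}

By successive conditioning, a strong $\delta$-perturbation is a $\delta$-perturbation.

\section{Main results}
\label{resultssection}

\begin{theorem}
\label{transition}
Consider the interval lattice with $d\geq2$, or the circle lattice with $d\geq1$. For every $\epsilon_*\in(0,\frac12)$ and every $k\geq2$, there are a local map $f$ and numbers $0<\epsilon_1<\epsilon_*<\epsilon_2<\frac12$ such that:
\begin{enumerate}
\item for every $\epsilon\in[\epsilon_1,\epsilon_2]$, there are at least $k$ translation invariant phases;
\item for every $\epsilon\in[0,\epsilon_2]$, the system on every finite torus has exactly one absolutely continuous invariant probability measure.
\end{enumerate}
\end{theorem}

The phases arise as limits of space-time averages, starting from regular product measures. By part 2, their coexistence is an effect of infinite volume. For the circle lattice, $F$ is in fact an analytic expanding map on every finite torus, for all $\epsilon\in[0,\epsilon_2]$.

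The weak coupling side of the transition is known. By \cite{KL}, if $f$ is a continuous, piecewise $C^2$ interval map with $\inf|f'|>2$, whose absolutely continuous invariant measure is unique and mixing, then there is exactly one phase for all sufficiently small $\epsilon$. This applies to our interval maps, since they eventually map every interval onto $[0,1]$ (see Section \ref{torisection}). Thus, for one and the same $f$, the number of phases changes as $\epsilon$ grows. Our circle maps belong to the class studied for weak coupling in \cite{BK}.

We derive Theorem \ref{transition} from the following result, which says that the symmetry of the coupling does not limit what the lattice can mimic.

\begin{theorem}
\label{mimic}
Consider either lattice, with $d\geq1$. Let $\epsilon_*\in(0,\frac12)$ and $\delta\in(0,1)$, and let $H$ be a cellular automaton. Then there are a local map $f$, numbers $0<\epsilon_1<\epsilon_*<\epsilon_2<\frac12$, and almost everywhere continuous functions $\varphi_a:X^{2d+1}\to[0,1]$, $a\in A$, with sum 1, such that the following holds.

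For every $\epsilon\in[\epsilon_1,\epsilon_2]$ and every $\eta_0\in A^{\Z^d}$, there are a product law for $x_0$ and a $\delta$-perturbation $\eta$ of $H$, starting from $\eta_0$, such that
\begin{enumerate}
\item $\PP(\eta_{t+1}(v)=a\mid x_0)=\varphi_a(x_t[v])$ for all $t$, $v$ and $a$;
\item the laws of the $x_t$ are regular, with a constant independent of $t$.
\end{enumerate}
For the circle lattice, the perturbation is strong. Moreover, part 2 of Theorem \ref{transition} holds for this $f$.
\end{theorem}

We combine this with two published results. In Toom's automaton, $d\geq2$, $A=\{0,1\}$, and $H(a_0,\ldots,a_{2d})$ is the majority of $a_0,a_1,a_2$. For $d>2$ it consists of separate copies of the planar automaton.

\medskip

\noindent{\bf Toom's theorem} \cite{toom}. {\it There is a $\delta>0$ such that every $\delta$-perturbation of Toom's automaton that starts from a constant configuration $a$ satisfies $\PP(\eta_t(v)=a)\geq\frac23$ for all $v$ and $t$.}

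\medskip

\noindent{\bf G\'acs's theorem} \cite[Section 2]{gacs}. {\it For $d=1$, there are a cellular automaton, a $\delta>0$, a map $\mathrm{bit}:A\to\{0,1\}$ and configurations $\xi^0,\xi^1$, such that every strong $\delta$-perturbation that starts from $\xi^i$ satisfies $\PP(\mathrm{bit}(\eta_t(v))=i)\geq\frac23$ for all $v$ and $t$.}

\medskip

\noindent{\it Proof of Theorem \ref{transition}}

Let $H$ be the product of $k$ copies of Toom's automaton if $d\geq2$, and of G\'acs's automaton if $d=1$. Take the corresponding $\delta$, and apply Theorem \ref{mimic}. This gives part 2.

Each component of a (strong) $\delta$-perturbation of $H$ is a (strong) $\delta$-perturbation of the single automaton. For each word in $\{0,1\}^k$, start the components in the configurations that store its bits. Average the law of $x_t$ over $0\leq t<T$ and over the translations in $[-T,T]^d$, and let $\mu$ be a weak limit point as $T\to\infty$. Since $F$ is continuous and commutes with translations, $\mu$ is invariant under both. It is regular by part 2 of Theorem \ref{mimic}.

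Let $\psi_j$ be the sum of the $\varphi_a$ over all symbols $a$ whose $j$-th component carries the bit 1. The marginals of $\mu$ are absolutely continuous, so the integrals of $\psi_j(x[0])$ converge along our subsequence. Therefore $\int\psi_j(x[0])\,d\mu$ is at least $\frac23$ if the $j$-th bit of the word is 1, and at most $\frac13$ otherwise. Hence different words give different phases.
\qed

\medskip

A similar argument shows that the lattice can oscillate collectively, with any period. The use of Toom's rule to stabilize a period goes back to \cite{bennett}.

\begin{theorem}
\label{oscillation}
Consider either lattice, with $d\geq2$. Let $\epsilon\in(0,\frac12)$ and $\tau\geq2$. There are a local map, a regular product law for $x_0$, and functions $\varphi_a\geq0$, $a\in\Z/\tau\Z$, with sum 1, such that $\E\,\varphi_a(x_t[v])\geq\frac23$ for all $v$, whenever $t+1\equiv a \bmod\tau$.
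\end{theorem}

\begin{proof}
Let $A=\Z/\tau\Z$. Let $H$ return $a+1$ if at least two of $a_0,a_1,a_2$ equal $a$, and $0$ if all three differ. Apply Theorem \ref{mimic} with $\eta_0=0$ and with $\delta$ from Toom's theorem. Define $\zeta$ by starting from all zeros and following Toom's rule, except that $\zeta$ is set to 1 wherever $\eta$ has an error. Then $\zeta$ is a $\delta$-perturbation of Toom's automaton. By induction, $\zeta_t(v)=0$ implies $\eta_t(v)\equiv t\bmod\tau$.
\end{proof}

The next four sections prove Theorem \ref{mimic}. From now on, $d$, $\epsilon_*$, $\delta$ and $H$ are fixed.

\section{A symmetric cellular automaton}
\label{automatonsection}

Our first task is to replace $H$ by a rule that ignores the order of the neighbors. In each time step, a site takes a fresh name. It then fills in a table, with one entry for each ordering of its neighbors, filed under their names. The site never learns which ordering is the true one, but the entries for the true ordering evolve according to $H$. Random names are a standard way to break symmetry in anonymous networks \cite{IR}.

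Let $n=|\D_2|$. We fix an integer $Q\geq5^d$ so large that
\begin{equation}
\label{beta}
\beta:=n^2(Q+1)^{n-1}\Big(\frac2Q\Big)^n+\frac{2n}{Q}\leq\delta^{|\D_4|}.
\end{equation}
The {\em names} are $1,\ldots,Q$. A {\em key} is a sequence of $2d+1$ names, an {\em entry} is a pair (key; symbol), and a {\em label} is a set of entries. There are finitely many labels. Below, $\pi$ ranges over the permutations of $\{1,\ldots,2d\}$.

For a naming $b$ of the sites, let
$$
\mathrm{key}_b(w,\pi)=\big(b(w),b(w+u_{\pi(1)}),\ldots,b(w+u_{\pi(2d)})\big).
$$
An injective naming $b$ of $\D_2$ {\em fits} the labels $s_0,\ldots,s_{2d}$ if, for every $i$, the label $s_i$ has exactly one entry for each of the keys $\mathrm{key}_b(u_i,\pi)$, and no other entries.

At most one naming fits. Indeed, $s_i$ reveals $b(u_i)$, and also the set $N_i$ of names of the neighbors of $u_i$. If $u_i$ and $u_j$ are perpendicular unit vectors, then $b(u_i+u_j)$ is the only element of $N_i\cap N_j$ other than $b(0)$. After that, $b(2u_i)$ is the only element of $N_i$ that has not been placed.

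\begin{definition}
\label{rule}
If $b$ fits $s_0,\ldots,s_{2d}$, let $a_i$ be the symbol filed in $s_i$ under $\mathrm{key}_b(u_i,\mathrm{id})$, and put
$$
h(s_0,\ldots,s_{2d})=H(a_0,\ldots,a_{2d}).
$$
If no naming fits, let $h$ be some fixed symbol. The {\em transition rule} is
$$
(s_0,b_0)\oplus(s_1,b_1),\ldots,(s_{2d},b_{2d})\longrightarrow s',
$$
where the label $s'$ consists of the entries
$$
\big(b_0,b_{\pi(1)},\ldots,b_{\pi(2d)};\ h(s_0,s_{\pi(1)},\ldots,s_{\pi(2d)})\big)\qquad\mbox{for all }\pi.
$$
\end{definition}

The notation is that of \cite{FL}: the pair before $\oplus$ belongs to the site itself, and the other pairs belong to its neighbors. Since $\pi$ runs through all permutations, $s'$ does not depend on the order of the neighbors.

\begin{lemma}
\label{onestep}
Let the sites of $v+\D_2$ have arbitrary labels $s(w)$ and distinct names $b(w)$. For $w\in v+\D_1$, let $s'(w)$ be given by the transition rule, and let $a(w)=h(s[w])$. Then $h(s'[v])=H(a[v])$.
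\end{lemma}

\begin{proof}
The naming $b(v+\cdot)$ fits $s'[v]$, and the symbol filed in $s'(w)$ under $\mathrm{key}_b(w,\mathrm{id})$ is $a(w)$.
\end{proof}

To encode $\eta_0$, we take a naming $b^*$ of $\Z^d$ that is injective on every translate of $\D_2$, for example by coordinates modulo 5. Let $s^*(w)$ consist of the entries $(\mathrm{key}_{b^*}(w,\pi);\eta_0(w))$. Then
\begin{equation}
\label{start}
h(s^*[v])=H(\eta_0[v])\qquad\mbox{for all }v.
\end{equation}

Next we choose intervals, in such a way that the coupling carries out the transition rule. Encoding a neighborhood in a single sum is a familiar device; see \cite{AC,OM}.

\begin{lemma}
\label{intervals}
For either lattice, there are numbers $0<\epsilon_1<\epsilon_*<\epsilon_2<\frac12$, pairwise disjoint closed intervals $\M(s,b)\subset(0,1)$ of positive length, and pairwise disjoint compact sets $\C(s)\subset(0,1)$ with nonempty interior, with the following property. If $\epsilon\in[\epsilon_1,\epsilon_2]$ and $y(v+u_i)\in\M(s_i,b_i)$ for $i=0,\ldots,2d$, then $\Phi(y)(v)\in\C(s')$, where $s'$ is given by the transition rule.
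\end{lemma}

\begin{proof}
Number the pairs $(s,b)$ by $j=1,2,\ldots$. A {\em combination} consists of a number $j_0$ and an unordered list $j_1,\ldots,j_{2d}$. To a combination we attach the polynomial
$$
P(z)=(1-\epsilon_*)z^{j_0}+\frac{\epsilon_*}{2d}\sum_{i=1}^{2d}z^{j_i}.
$$
Only the coefficient of $z^{j_0}$ exceeds $\frac12$. So $P$ determines $j_0$, and then the whole combination. Choose $z\in(0,1)$ at which these finitely many polynomials have different values.

Represent pair number $j$ by the point $\frac12+\theta z^j$. At $\epsilon=\epsilon_*$, the coupling sends a combination to $\frac12+\theta P(z)$ in the interval lattice, and to $\frac12+\theta P(z)+O(\theta^3)$ in the circle lattice. Fix $\theta>0$ so small that these values are all different and close to $\frac12$.

Now take short intervals $\M(s,b)$ around the representing points, and a short interval $[\epsilon_1,\epsilon_2]$ around $\epsilon_*$. By continuity, the values of $\Phi(y)(v)$ for different combinations lie in disjoint closed intervals. Let $\C(s')$ be the union of these intervals over all combinations with outcome $s'$, together with one extra interval of positive length. We choose the extra intervals disjoint from each other and far from $\frac12$.
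\end{proof}

For both lattices, we will give each site a label $s_t(v)$ and a name $b_t(v)$ at each time. We also allow the name 0, which means that $f$ has missed its target. We will always have
\begin{equation}
\label{hit}
f(x_t(v))\in\M(s_t(v),b_t(v))\qquad\mbox{whenever }b_t(v)\neq0.
\end{equation}
The perturbation of Theorem \ref{mimic} is then defined by
$$
\eta_{t+1}(v)=h(s_t[v]),\qquad t\geq0.
$$
We say that $v$ is {\em misread} at time $t$ if $x_t(v)\in\C(s)$ for some $s\neq s_t(v)$. We call a naming of $v+\D_2$ {\em bad} if it contains a 0 or a repetition. There are at most $n^2(Q+1)^{n-1}$ bad namings.

\begin{lemma}
\label{errors}
If there is an error at $(v,1)$, then $s_0(w)\neq s^*(w)$ for some $w\in v+\D_1$. If there is an error at $(v,t+1)$ with $t\geq1$, then $b_{t-1}$ is bad on $v+\D_2$, or a site of $v+\D_1$ is misread at time $t$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{start}. For the second, suppose that neither alternative holds. By \eqref{hit} and Lemma \ref{intervals}, the labels $s_t$ on $v+\D_1$ result from $(s_{t-1},b_{t-1})$ by the transition rule. Lemma \ref{onestep} now gives $\eta_{t+1}(v)=H(\eta_t[v])$.
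\end{proof}

Finally, every finite set $S$ of space-time points has a subset $S'$, found greedily, such that
\begin{equation}
\label{sparse}
|S'|\geq|S|/|\D_4|,\quad\mbox{and the sets }(v+\D_2)\times\{t\},\ (v,t)\in S',\mbox{ are disjoint.}
\end{equation}
By \eqref{beta}, it will suffice to bound the probability of errors on all of $S'$ by $\beta^{|S'|}$.

\section{The interval lattice}
\label{intervalsection}

For each label $s$, choose an increasing piecewise linear homeomorphism $f_s$ of $[0,1]$, such that $f_s^{-1}(\M(s,b))$ has length $1/(Q+1)$ for $b=1,\ldots,Q$. Let $\M(s,0)$ be the complement in $[0,1]$ of these $Q$ intervals $\M(s,b)$. Its preimage also has measure $1/(Q+1)$.

The last parameter is a large integer $N$. Divide $[0,1]$ into the {\em cells} $I_j=[\frac jN,\frac{j+1}N]$. For large $N$, a cell meets at most one of the sets $\C(s)$. If it meets $\C(s)$ we give it the label $s$, and otherwise we give it an arbitrary label. On a cell $I_j$ with label $s$, we define
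$$
f(x)=\begin{cases}f_s(Nx-j)&\mbox{if $j$ is even,}\\ f_s(j+1-Nx)&\mbox{if $j$ is odd.}\end{cases}
$$
This map is continuous, and maps every cell monotonically onto $[0,1]$. It satisfies $|f'|\geq cN$, with $c>0$ independent of $N$.

The label of a point $x$ is the label $s$ of its cell (the left one, if there are two). Its name is the $b\in\{0,\ldots,Q\}$ with $f(x)\in\M(s,b)$. Let $s_t(v)$ and $b_t(v)$ be the label and the name of $x_t(v)$. Then \eqref{hit} holds, and no site is ever misread. Part 1 of Theorem \ref{mimic} holds with $\varphi_a$ the indicator of a finite union of boxes.

Fix an interval of positive length in each $\C(s)$. We take the $x_0(v)$ independent, and uniform on the interval in $\C(s^*(v))$. Then $s_0=s^*$.

We need a one-dimensional estimate of the type introduced by Lasota and Yorke \cite{LY}. Functions on $[0,1]$ are extended by zero, and $\Var$ denotes the total variation on $\R$. By $f_*\rho$ we mean the density of the image under $f$ of the measure with density $\rho$.

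\begin{lemma}
\label{onedim}
There is a constant $C_0$, independent of $N$, with the following property. Let $\rho\geq0$ have bounded variation, and let $B$ be either $[0,1]$, or the set of points with one given name. Then
\begin{equation}
\label{variation}
\Var f_*(\rho\ind_B)\leq C_0\Big(\int\rho+\frac2N\Var\rho\Big).
\end{equation}
In the second case, we also have
\begin{equation}
\label{mass}
\int_B\rho\leq\frac1Q\Big(\int\rho+\frac1N\Var\rho\Big).
\end{equation}
\end{lemma}

\begin{proof}
On each cell, $\sup_{I_j}\rho\leq N\int_{I_j}\rho+\Var_{I_j}\rho$. Therefore
\begin{equation}
\label{sups}
\frac1N\sum_j\sup_{I_j}\rho\leq\int\rho+\frac1N\Var\rho.
\end{equation}
A name occupies a fraction $1/(Q+1)$ of each cell, so \eqref{mass} follows.

Let $z_j$ be the inverse of $f$ on $I_j$. Then
$$
f_*(\rho\ind_B)=\frac1N\sum_j(\rho\circ z_j)\,g_j,
$$
where each $g_j$ is one of the step functions $(f_s^{-1})'$ and $(f_s^{-1})'\ind_{\M(s,b)}$. This finite list of functions does not depend on $N$. Let $C_0$ bound their suprema and their variations. As $z_j$ is monotone, $(\rho\circ z_j)g_j$ has variation at most $C_0(\Var_{I_j}\rho+\sup_{I_j}\rho)$. Summing over $j$ and using \eqref{sups}, we get \eqref{variation}.
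\end{proof}

To pass from one site to the whole lattice, we vary only the initial value at the tip of a light cone. A similar use of the extreme coordinate is standard for permutive cellular automata \cite{hedlund}.

\begin{lemma}
\label{names}
For $N$ large enough, the following holds for all $\epsilon\in[\epsilon_1,\epsilon_2]$ and all $\eta_0$. If names in $\{0,\ldots,Q\}$ are prescribed on a finite set $S$ of space-time points, then the probability that $b_t(v)$ is the prescribed name for all $(v,t)\in S$ is at most $(2/Q)^{|S|}$.
\end{lemma}

\begin{proof}
Put $\alpha=\epsilon/2d$ and $\|\rho\|=\max\{\int\rho,\frac1N\Var\rho\}$. Take $N$ so large that all initial densities have $\|\rho\|=1$, and that $3C_0/(\alpha N)\leq2/Q$ for all $\epsilon\geq\epsilon_1$.

For $\gamma\in[0,1-\alpha]$, let $\tilde\rho$ be the density of the image of $\rho\ind_B$ under $x\mapsto\alpha f(x)+\gamma$. The affine map multiplies the variation by $1/\alpha$, so \eqref{variation} gives $\frac1N\Var\tilde\rho\leq\frac2Q\|\rho\|$. Since $\int\tilde\rho=\int_B\rho$, we find with \eqref{mass} that
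\begin{equation}
\label{contract}
\|\tilde\rho\|\leq\|\rho\|\ \mbox{ if }B=[0,1],\qquad\|\tilde\rho\|\leq\frac2Q\|\rho\|\ \mbox{ if $B$ belongs to one name.}
\end{equation}

For $z\in\Z^d$, call $\{(z-te_1,t):t\geq0\}$ the {\em diagonal} of $z$. The diagonals partition space-time. Along the diagonal of $z$, the values $Y_t=x_t(z-te_1)$ satisfy
$$
Y_0=x_0(z),\qquad Y_{t+1}=\alpha f(Y_t)+\gamma_t,
$$
where $\gamma_t\in[0,1-\alpha]$ is the contribution of the site $z-(t+1)e_1$ and of its other $2d-1$ neighbors. All those sites have first coordinate at most $z_1-t-1$. Since $x_t(w)$ depends only on $x_0$ in $w+\D_t$, each $\gamma_t$ depends only on the $x_0(w)$ with $w_1<z_1$.

Let $E_z$ be the event that the names are as prescribed on the part $S_z$ of $S$ in the diagonal of $z$. Condition on all $x_0(w)$ with $w\neq z$. Then the $\gamma_t$ are constants. We follow the density of $Y_t$, and at each point of $S_z$ we discard the mass that has the wrong name. By \eqref{contract}, the remaining mass is
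$$
\PP\big(E_z\mid x_0(w),\ w\neq z\big)\leq(2/Q)^{|S_z|}.
$$

Among the finitely many $z$ with $S_z\neq\emptyset$, take one with maximal $z_1$. None of the other events $E_{z'}$ depends on $x_0(z)$. We may therefore integrate over $x_0(z)$ first, which removes $E_z$ and gives a factor at most $(2/Q)^{|S_z|}$. Repeating this proves the lemma.
\end{proof}

We record one more fact, valid for both lattices. On a finite torus, $D\Phi-I$ is a symmetric matrix whose absolute row sums are at most $2\epsilon$. Hence, for $\epsilon\leq\epsilon_2$,
\begin{equation}
\label{inverse}
\mbox{the absolute row and column sums of $(D\Phi)^{-1}$ are at most }L:=\frac1{1-2\epsilon_2}.
\end{equation}

\medskip

\noindent{\it Proof of Theorem \ref{mimic} for the interval lattice, except for the last assertion}

By Lemma \ref{errors}, there are no errors at time 1, and every later error requires a bad naming. Take $S'$ as in \eqref{sparse}. We sum the bound of Lemma \ref{names} over all choices of a bad naming for each point of $S'$. This bounds the probability of errors on all of $S'$ by $\beta^{|S'|}$. So $\eta$ is a $\delta$-perturbation.

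For regularity we argue as in \cite{KK}. For a probability density $\rho$ on $[0,1]^\Lambda$, extended by zero, let $V(\rho)$ be the maximum over $v$ of the total mass of the measure $|\partial_v\rho|$. If we apply $f$ in the coordinate $v$, then by \eqref{variation}, integrated over the other coordinates, this mass becomes at most $C_0(1+2V(\rho)/N)$. Applying $f$ in another coordinate commutes with $\partial_v$, and does not increase the mass. By \eqref{inverse}, the linear map $\Phi$ multiplies $V$ by at most $L$. So for $N\geq4LC_0$ and every $\epsilon\in[0,\epsilon_2]$,
\begin{equation}
\label{LYlattice}
V(F_*\rho)\leq\tfrac12V(\rho)+LC_0.
\end{equation}
Thus $V$ stays bounded, uniformly in $t$ and $\Lambda$. Any finitely many coordinates of $x_t$ have the same law on $\Z^d$ as on a large torus with the same initial laws in a large box. This proves part 2.
\qed

\section{The circle lattice}
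\label{circlesection}

G\'acs's theorem asks for estimates that are conditional on the past. The argument with diagonals does not give these. Moreover, conditioning on labels with sharp boundaries would destroy the smoothness of the densities. We therefore read off the labels with some extra randomness, which has no influence on $x_t$.

For each label $s$ and each $m\in\{1,\ldots,Q\}$, choose a positive, real analytic probability density $q_{s,m}$ on $X$, with mass at least $1-1/Q$ on $\M(s,m)$. Let $q_s=\frac1Q\sum_mq_{s,m}$. Next choose positive, real analytic functions $\chi_s$ on $X$ with $\sum_s\chi_s=1$, and put
$$
p(x,y)=\sum_s\chi_s(x)q_s(y).
$$
We require that
\begin{equation}
\label{read}
\chi_s(x)q_s(y)\geq(1-1/Q)\,p(x,y)\qquad\mbox{for all }x\in\C(s)\mbox{ and }y\in X.
\end{equation}
To achieve this, take positive trigonometric polynomials that are close to 1 on $\C(s)$ and close to 0 on the other sets $\C(s')$, and divide them by their sum. This works because the $q_s$ are bounded above and away from zero. Finally, choose positive smooth probability densities $r_s$ with mass at least $1-1/Q$ on $\C(s)$. We take the $x_0(v)$ independent, with densities $r_{s^*(v)}$.

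Again the last parameter is a large integer $N$. For real $x$ and $y$, let $G(x,y)=\int_0^yp(x,z)\,dz$, and define $f$ by
$$
G(x,f(x))=Nx.
$$
We have $G_y=p>0$, $G(x+1,y)=G(x,y)$ and $G(x,y+1)=G(x,y)+1$. So $f$ is real analytic and $f(x+1)=f(x)+N$, which means that $f$ defines a circle map. The derivative $G_x$ is periodic in both variables, hence bounded. For large $N$, we get
\begin{equation}
\label{slope}
f'(x)=\frac{N-G_x(x,f(x))}{p(x,f(x))}\geq cN,
\end{equation}
with $c>0$ independent of $N$.

Given the whole orbit, we draw pairs $(s_t(v),m_t(v))$, independently for all $v$ and $t$. If $x_t(v)=x$, then the pair $(s,m)$ has probability
\begin{equation}
\label{draw}
\frac{\chi_s(x)\,q_{s,m}(f(x))}{Q\,p(x,f(x))}.
\end{equation}
We put $b_t(v)=m_t(v)$ if $f(x_t(v))\in\M(s_t(v),m_t(v))$, and $b_t(v)=0$ otherwise. Then \eqref{hit} holds. Part 1 of Theorem \ref{mimic} holds with continuous functions $\varphi_a$, which are sums of products of the expressions \eqref{draw}. By \eqref{read}, given the orbit, sites are misread independently, each with probability at most $1/Q$.

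Let $\HH_t$ denote all pairs drawn before time $t$.

\begin{lemma}
\label{smooth}
There is a constant $K$ such that the following holds for $N$ large enough. Take any finite torus, any $\epsilon\leq\epsilon_2$, and any product of the densities $r_s$ as initial law. Then for every $t$:
\begin{enumerate}
\item given $\HH_t$, the configuration $x_t$ has a positive smooth density $\rho$, with $|\partial_v\log\rho|\leq K$ for all $v$;
\item given $\HH_t$ and $s_t$, the probability that $b_t$ takes prescribed values on a set $S$ of sites is at most $(2/Q)^{|S|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K_0$ bound the logarithmic derivatives of all $q_{s,m}$ and all $r_s$, and put
$$
K=L(K_0+1+4\pi L).
$$
Then claim 1 holds for $t=0$. We assume claim 1 at time $t$, and prove claim 2 at time $t$ and claim 1 at time $t+1$.

Put $y=f(x_t)$. By \eqref{slope} and \eqref{draw}, the joint density of $(s_t,m_t,y)$ given $\HH_t$ is
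\begin{equation}
\label{joint}
R_s(y)\prod_v\frac{q_{s(v),m(v)}(y(v))}{Q},
\end{equation}
where
$$
R_s(y)=\sum_{x:\,f(x)=y}\rho(x)\prod_v\frac{\chi_{s(v)}(x(v))}{N-G_x(x(v),y(v))}.
$$
Locally, each preimage $x$ is a smooth function of $y$. Its coordinate $x(v)$ depends only on $y(v)$, with derivative $1/f'\leq1/(cN)$. The logarithmic derivative of a term of $R_s$ with respect to $y(v)$ is therefore
$$
\frac{\partial_v\log\rho+(\log\chi_{s(v)})'}{f'}+\frac{G_{xx}/f'+G_{xy}}{N-G_x}.
$$
This is $O((K+1)/N)$, uniformly in the torus and in $t$. All terms of $R_s$ are positive, so for large $N$,
\begin{equation}
\label{flat}
|\partial_v\log R_s|\leq1.
\end{equation}

The circle has diameter $\frac12$. So if only $y(v)$ varies, then $R_s$ changes by a factor of at most $e^{1/2}<2$. Condition on $\HH_t$, on $s_t$, and on $(m_t(w),y(w))$ for all $w\neq v$. By \eqref{joint}, the pair $(m_t(v),y(v))$ then has density at most $2q_{s_t(v),m}(\cdot)/Q$. It follows that each value of $b_t(v)$, including 0, has conditional probability at most $2/Q$. Applying this to the sites of $S$ in turn, we get claim 2.

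Given $\HH_{t+1}$, the density $\sigma$ of $y$ satisfies $|\partial_v\log\sigma|\leq K_0+1$, by \eqref{joint} and \eqref{flat}. The lift of $\Phi$ to $\R^\Lambda$ is the identity plus a periodic contraction, so $\Phi$ is a diffeomorphism of $X^\Lambda$. The density of $x_{t+1}$ is thus $(\sigma/\det D\Phi)\circ\Phi^{-1}$. Each of the $2d$ edges at $v$ contributes to four entries of $\partial_vD\Phi$, each time at most $2\pi\epsilon/2d$ in absolute value. The absolute values of all entries therefore sum to at most $8\pi\epsilon\leq4\pi$. By \eqref{inverse},
$$
|\partial_v\log\det D\Phi|=\big|\mathrm{tr}\big((D\Phi)^{-1}\partial_vD\Phi\big)\big|\leq4\pi L.
$$
The chain rule and \eqref{inverse} now bound the logarithmic derivatives of the density of $x_{t+1}$ by $L(K_0+1+4\pi L)=K$.
\end{proof}

\noindent{\it Proof of Theorem \ref{mimic} for the circle lattice, except for the last assertion}

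The values, labels and names in a bounded region of space-time have the same joint law on $\Z^d$ as on a large torus. By the first claim of Lemma \ref{smooth} and integration by parts, the law of $x_t$ is regular with constant $K$. This proves part 2.

Let $E$ be an event that depends on finitely many labels up to time $t$. By the second claim of the lemma, we have on $\Z^d$ that
$$
\PP(E\mbox{ and $b_t$ takes prescribed values on }S)\leq(2/Q)^{|S|}\,\PP(E).
$$
By the monotone class theorem, this extends to all events $E$ determined by $s_0,\ldots,s_t$.

Now consider errors at a time $t+1\geq2$, on a set $S'$ as in \eqref{sparse}. We condition on $s_0,\ldots,s_{t-1}$, which determine $\eta_0,\ldots,\eta_t$. By Lemma \ref{errors}, each error has a cause: either a particular bad naming at time $t-1$, or a particular site misread at time $t$. Fix a cause for each point of $S'$. The bad namings each cost a factor $(2/Q)^n$, by the inequality above. The misread sites each cost a further factor $1/Q$, since that bound holds given the orbit and all other draws. Summing over the causes gives at most $\beta^{|S'|}$.

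For errors at time 1, note that the events $s_0(w)\neq s^*(w)$ are independent, and that each has probability at most $2/Q$. This gives at most $(2n/Q)^{|S'|}\leq\beta^{|S'|}$. So $\eta$ is a strong $\delta$-perturbation.
\qed

\section{Uniqueness on finite tori}
\label{torisection}

\noindent{\it Proof of the last assertion of Theorem \ref{mimic}}

For both lattices, we take $N$ so large that $|f'|\geq4L$. Fix a finite torus $\Lambda$ and $\epsilon\in[0,\epsilon_2]$.

For the circle lattice, \eqref{inverse} shows that $DF$ stretches every vector by a factor of at least 4. A $C^2$ expanding map of a compact connected manifold has exactly one absolutely continuous invariant probability measure \cite{KS}, so this case is finished.

We turn to the interval lattice, and write $|\cdot|$ for Lebesgue measure on $X^\Lambda$. By \eqref{LYlattice}, the images of Lebesgue measure under the maps $F^t$ are regular with a common constant. A limit point of their averages is invariant and absolutely continuous. To prove uniqueness, we show that every measurable set $W$ with $F^{-1}W=W$ and $|W|>0$ contains almost every point of $\Phi(X^\Lambda)$. All cubes below have sides parallel to the axes.

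\medskip

{\it Step 1: $W$ contains almost every point of some cube.}
Let $\Gamma$ be the set of endpoints of the linear pieces of $f$, including 0 and 1. Let $Z_t(x)$ be the set of points $x'$ such that, for all $j<t$, every coordinate of $F^jx'$ lies in the same linear piece as that of $F^jx$. On $Z_t(x)$, the map $F^t$ is affine, and by \eqref{inverse} it stretches distances in the maximum norm by at least $4^t$. So the diameters of the $Z_t(x)$ tend to zero. By martingale convergence,
\begin{equation}
\label{density}
|W\cap Z_t(x)|/|Z_t(x)|\to1\qquad\mbox{for almost every }x\in W.
\end{equation}

Let $r>0$. Call $x$ {\em $t$-exceptional} if, for some $j<t$, a coordinate of $F^jx$ lies within $4^{j-t}r$ of $\Gamma$. By \eqref{LYlattice}, the one-dimensional marginals of the images of Lebesgue measure have uniformly bounded densities. So the $t$-exceptional points have measure at most $Cr$, with $C$ independent of $t$ and $r$. We fix $r$ such that $Cr<|W|/2$.

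If $x$ is not $t$-exceptional, then $F^jZ_j(x)$ contains the cube of radius $4^{j-t}r$ around $F^jx$, for all $j\leq t$. This follows by induction in $j$: for $j<t$, that cube lies in a single product of linear pieces, and its image contains a cube four times as wide.

By \eqref{density} and Egorov's theorem, we can choose points $x^{(t)}$ that are not $t$-exceptional, and for which the ratio in \eqref{density} tends to 1. Since $F^t$ is affine on $Z_t(x^{(t)})$ and $W$ is invariant, the cubes $B_t$ of radius $r$ around $F^tx^{(t)}$ satisfy $|B_t\setminus W|\to0$. A subsequence of these cubes converges to a cube $B\subseteq X^\Lambda$ with $|B\setminus W|=0$.

\medskip

{\it Step 2: some image of $B$ contains $\Phi(X^\Lambda)$.}
An interval of length $l$ either contains a cell, or has at least half of its length in one cell. So its image under $f$ contains an interval of length $\min\{1,2Ll\}$. By \eqref{inverse}, the image under $F$ of a cube of side $l$ therefore contains either $\Phi(X^\Lambda)$, or a cube of side $2l$. The side cannot double forever, and this proves the claim.

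\medskip

The map $F$ is Lipschitz, so it sends null sets to null sets. Hence $W$ contains almost every point of $\Phi(X^\Lambda)$, which has positive measure. The same cannot be true of the complement of $W$, which is also invariant. So every invariant set has Lebesgue measure 0 or 1.

For a continuous function $\varphi$, the upper limit of the time averages of $\varphi$ is thus Lebesgue almost everywhere equal to a constant. By the ergodic theorem, this constant equals $\int\varphi\,d\mu$ for every absolutely continuous invariant probability measure $\mu$. So there is only one such measure.
\qed

\section{Open problems}
\label{openproblems}

\subsection{The interval lattice in dimension one}~

\medskip

Theorem \ref{transition} does not cover the interval lattice with $d=1$. Theorem \ref{mimic} does hold in that case, but it gives only a $\delta$-perturbation, whereas G\'acs's theorem, in the form we quoted, needs a strong one. A version of that theorem for all $\delta$-perturbations would prove the following, with no change in our argument.

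\begin{conjecture}
Theorem \ref{transition} also holds for the interval lattice with $d=1$.
\end{conjecture}

\subsection{Simple maps}~

\medskip

Our local maps have an enormous number of branches, and they depend on $\epsilon_*$. It remains open to prove a phase transition for a map with few branches, such as the one in \cite{MH}. There the order seems to arise as in the Ising model, and we do not expect a comparison with Toom's automaton to explain it.

\subsection{A critical $\epsilon$?}~

\medskip

For our interval maps, there is one phase near $\epsilon=0$, and there are several near $\epsilon_*$. We do not know what happens in between or beyond, because Lemma \ref{intervals} is tuned to $\epsilon_*$. Is there a local map with a single critical value $\epsilon_c$, such that the phase is unique for $\epsilon<\epsilon_c$ and not unique for $\epsilon_c<\epsilon<\frac12$, while uniqueness holds on all finite tori?

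\end{document}
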